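\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,fullpage}
\def\CC{{\mathbb C}}
\def\DD{{\mathbb D}}
\def\FFF{{\cal F}}
\def\id{{\rm id}}
\def\dist{{\rm dist}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{remark}{Remark}[section]
\newenvironment{proof}{{\sc Proof.}}{$\;\square$\medskip}
\def\Definition{\smallbreak\noindent{\bf Definition: \ }}

\begin{document}
\title{Invariant densities for polynomials and the family $\int Pe^Q$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every invariant probability measure on the Julia set of a polynomial is singular with respect to area, and that the same holds for every entire function whose derivative has the form $Pe^Q$ with $P,Q$ polynomials. We also describe the absolutely continuous invariant probabilities of an arbitrary entire function with finitely many singular values.
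\end{abstract}

\section{Introduction}

A basic problem in the ergodic theory of holomorphic maps is to decide when the Julia set carries an invariant probability measure that is absolutely continuous with respect to area. For rational maps, Ledrappier \cite{Le} showed that such a measure of positive entropy exists only if the Julia set is the sphere; see also \cite{D2}. For polynomials this leaves the case of entropy zero, which became a real question when Julia sets of positive area were found \cite{BC,AL}. Expansion is of no help there: for unicritical polynomials, almost every point of such a set has Lyapunov exponent zero \cite{LPS}.

Particular invariant sets are better understood. Postcritical sets of neutral quadratic polynomials have been analysed by renormalization \cite{AC,Li1}, and non-linearizable hedgehogs are uniquely ergodic \cite{PM}. Lim \cite{Li2} has found measure-theoretic restrictions on invariant sets on which the map is injective. To our knowledge the question itself has been open in every degree.

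Polynomials are the simplest members of the family $\FFF$ of non-affine entire functions with $f'=Pe^Q$, where $P$ and $Q$ are polynomials. The transcendental members pose a second difficulty, because their Julia sets may be the whole plane. Absolutely continuous invariant probabilities were ruled out for Misiurewicz exponential maps in \cite{DS,KS1}, and there is a criterion for their existence for Misiurewicz meromorphic maps \cite{KS2,D1}. These results all restrict the singular orbits. For the subfamily $\lambda e^z$, Dobbs \cite{D3} conjectured that no restriction is needed.

We prove that {\em for every $f\in\FFF$, and in particular for every polynomial of degree at least two, all invariant probability measures on the Julia set are singular}. The absolutely continuous ones therefore live on Siegel disks. No assumption is made on the singular orbits. The first step applies to every entire function with finitely many singular values: an absolutely continuous invariant probability on the Julia set must be equivalent to area on the whole plane and have positive entropy.

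For the transcendental maps our argument has a parallel in an idea of Keen and Kotus \cite{KK}. In the tangent family they replaced superattracting cycles by limiting cycles that run from infinity, through an asymptotic tract, to an asymptotic value, and then along its orbit back to infinity. These are now called {\em virtual cycles} \cite{ABF}. Near one of them a piece of a tract is carried back into a tract, and this locates the hyperbolic components. We shall see that a map in $\FFF$ follows an approximate virtual cycle from every depth in a tract outside a sparse set, whatever its singular orbits do. Orbits remain in these cycles too long for an invariant measure to be finite. To use this we must know that the measure charges the tracts, and most of our work goes into that.

Section 2 collects background and states the general theorem. Section 3 contains two lemmas on inverse branches. Sections 4 and 5 treat measures for which the map is, respectively, non-invertible and invertible; together they settle the polynomial case. Section 6 treats the transcendental members of $\FFF$.

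\section{Basics}

\subsection{Entire functions of finite type}

Throughout, $f$ is a non-affine entire function, possibly a polynomial, whose set $S\subset\CC$ of critical and asymptotic values is finite. The singular values of $f^n$ lie in $S_n=\bigcup_{j<n}f^j(S)$, and $\#S_n\le n\#S$. We write $J$ for the Julia set, $|X|$ for the area of $X$, and $c,C$ for positive constants.

A {\em branch} of $g^{-1}$ on a disk is a holomorphic right inverse of $g$. It is univalent and continues along any path that avoids the singular values. Two branches on the same disk are equal if their images meet. We call the disk {\em maximal} if the branch extends to no larger concentric disk.

Recall \cite{Be} that $J$ is completely invariant and is the closure of the repelling periodic points. There is at most one exceptional point. If an open set $U$ meets $J$, then any compact set that avoids the exceptional point lies in $f^n(U)$ for all large $n$. Two consequences are:
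\begin{itemize}
\item[(J1)] if infinitely many iterates are uniformly bounded on a disk, the disk misses $J$;
\item[(J2)] the iterates cannot all be injective on a disk that meets $J$.
\end{itemize}

\subsection{Invariant densities}

An {\em invariant density} is a function $h\ge0$ such that $m=h\,dA$ is an invariant probability measure. Invariance means that
\begin{equation}\label{inv}
h(w)=\sum_{f(z)=w}\frac{h(z)}{|f'(z)|^2}\qquad\text{for almost every }w.
\end{equation}
Put $\beta(z)=h(z)/\big(h(f(z))|f'(z)|^2\big)$. Then $0<\beta\le1$ almost everywhere for $m$, and the values of $\beta$ on the preimages of a typical point add up to $1$. We call $h$ {\em invertible} if $\beta=1$ almost everywhere for $m$. By the ergodic theorem the invariant function
$$\chi(z)=-\lim_{n\to\infty}\frac1n\sum_{k<n}\log\beta(f^k(z))\in[0,\infty]$$
is defined, and $\beta=1$ almost everywhere on $\{\chi=0\}$. So $h$ is a convex combination of an invertible density and one with $\chi>0$ almost everywhere.

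\Definition A compact set $G$ is {\em regular} if $h|_G$ is positive and continuous and
$$t^{-2}\int_{D(x,t)}|h-h(x)|\,dA\to0\quad\text{as }t\to0,\text{ uniformly for }x\in G.$$
By the theorems of Lebesgue, Lusin and Egorov there are regular sets with $m(G)$ arbitrarily close to $1$.
\smallbreak

A recurrent, non-periodic point of the Fatou set lies in a Siegel disk. The part of $m$ off $J$ is therefore carried by Siegel disks, and every cycle of Siegel disks does carry invariant densities. For the Julia set we shall prove:

\begin{thm}\label{main}
Suppose $f$ has an invariant density $h$ that vanishes off $J$. Then $J=\CC$, and $h$ has a positive essential lower bound on every compact set that avoids the exceptional point. Moreover $h$ is the only invariant density, it is ergodic, and it is not invertible, so its entropy is positive.
\end{thm}

\begin{cor}\label{poly}
Every invariant probability measure on the Julia set of a polynomial of degree at least two is singular with respect to area.
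\end{cor}

\begin{proof}
Images and preimages of null sets are null, so the absolutely continuous part of an invariant measure is invariant. It vanishes by theorem~\ref{main}, since $J\ne\CC$.
\end{proof}

\section{Inverse branches}

The lemmas of this section bound geometric complexity by the number of singular values. In this they resemble the hyperbolic area estimates of Ye, as used in \cite{DPU}.

Let $Z\subset\CC$ be finite. List its points so that each is as far as possible from the set of its predecessors. Let $\gamma(a)$ be that distance, with $\gamma=\infty$ for the first point. For any $t>0$, the points with $\gamma\ge t$ are at least $t$ apart, and every point of $Z$ is within $t$ of one of them. Set $C_0=10^5$.

\begin{lemma}\label{obst}
For each integer $M\ge1$ there is $\epsilon(M)>0$ with the following property. Let $g$ be entire with singular values in $Z$, and let $\phi$ be a branch of $g^{-1}$ on a maximal disk $D(w,\sigma)$. Suppose $|A\circ\phi-\id|\le\epsilon(M)\sigma$ on $D(w,\sigma/2)$ for some invertible affine map $A$. Then at least $M$ points $a\in Z$ satisfy
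$$|a-w|\le4\sigma,\qquad \sigma/(C_0M)\le\gamma(a)\le\sigma .$$
\end{lemma}

\begin{proof}
Normalize so that $w=0$, $\sigma=1$ and $A=\id$, and suppose there are counterexamples with $\phi\to\id$. At most $81$ points of $Z$ with $|a|\le4$ have $\gamma(a)>1$. Hence $Z\cap D(0,3)$ is covered by $M+81$ disks of radius $1/(C_0M)$. Along a subsequence it lies in fixed closed disks whose diameters add up to less than $1/100$. These miss some circle $|z|=\rho$ with $3/2<\rho<2$, and some radial segment joining $|z|=1/4$ to that circle.

Continue $\phi$ along the segment and once round the circle, using a fixed chain of small disks. Each continuation is univalent, so by Koebe's theorem and the identity theorem each tends to the identity. The first and last elements on the circle then have overlapping images, and so coincide. Thus the circle lifts to a Jordan curve around $\phi(0)$ that $g$ maps bijectively onto it. As $g$ has no poles, the argument principle shows that $g$ maps the interior of this curve conformally onto $D(0,\rho)$. This contradicts maximality.
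\end{proof}

\Definition Put $\epsilon_0=\min(\epsilon(1),10^{-3})$. A point $w$ is {\em tame} for $g$ if some branch $\phi$ of $g^{-1}$ on a maximal disk $D(w,\sigma)$ satisfies $|\phi-\id|\le\epsilon_0\sigma$ on $D(w,\sigma/2)$.

\begin{lemma}\label{tame}
A non-affine entire function $g$ with singular values in $Z$ has at most $C\#Z$ tame fixed points, where $C$ is absolute.
\end{lemma}

\begin{proof}
Let $w_1,w_2$ be tame, with branches $\phi_1,\phi_2$ and radii $\sigma_1\ge\sigma_2$, and suppose the disks $D(w_k,\sigma_k/10)$ meet. Then $\phi_2(w_2)$ lies in $\phi_1(D(w_1,\sigma_1/2))$, where $g$ is injective. So the branches agree, and $\sigma_2\ge4\sigma_1/5$. In the same way, the branch at a tame fixed point fixes that point.

Choose a maximal family of tame points $w_k$ for which the disks $D(w_k,\sigma_k/100)$ are disjoint. Lemma~\ref{obst} assigns to each a point $a\in Z$ with $|a-w_k|\le4\sigma_k$ and $\gamma(a)\le\sigma_k\le C_0\gamma(a)$. Comparing areas, each $a$ is used a bounded number of times. The family therefore has at most $C\#Z$ members.

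Every tame point lies in some $D(w_k,\sigma_k/20)$. The branches define a single holomorphic function $u=\phi-\id$ on the union of the disks $D_k=D(w_k,\sigma_k/10)$. Take Lipschitz functions $0\le\psi_k\le1$, equal to $1$ on $D(w_k,\sigma_k/20)$ and compactly supported in $D_k$, with $|\nabla\psi_k|\le C/\sigma_k$. Put $\psi=\max\psi_k$. The number of tame fixed points is at most
$$\sum_{u(z)=0}\psi(z)\le-\frac1{2\pi}\int\nabla\psi\cdot\nabla\log|u|\,dA
\le C\sum_k{}'\ \frac1{\sigma_k}\int_{D_k}\left|\frac{u'}{u}\right|dA .$$
The last sum omits those $D_k$ that consist of tame points, since $\psi=1$ on them.

If $D_k$ contains a point that is not tame, then $\sup|u|\ge0.9\,\epsilon_0\sigma_k$ on $D(w_k,0.65\,\sigma_k)$. Rescaled to the unit disk, such branches lie in a compact family of univalent maps that does not contain the identity. So each term of the sum is bounded.
\end{proof}

\section{The Julia set: non-invertible densities}

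Under hypotheses on the Lyapunov exponent the next result is known \cite{Le,D2}. Since $\log|f'|$ need not be integrable here, we count branches instead, following Lyubich \cite{Ly1}.

\begin{prop}\label{noninv}
If $\chi>0$ almost everywhere for $m$, then $h$ has a positive essential lower bound on some disk.
\end{prop}

\begin{proof}
Choose $z_0$ with law $m$, and choose successive preimages $z_{-1},z_{-2},\dots$ with probabilities $\beta$. This process is stationary. By the ergodic theorem there are $c>0$, $k_0$ and an event $Y$ of probability greater than $1/2$ on which
$$\beta(z_{-1})\cdots\beta(z_{-k})\le e^{-ck}\qquad(k\ge k_0).$$
Increase $k_0$ so that $\#S\sum_{k\ge k_0}e^{-ck}<1/4$. Up to a null set, the plane is a disjoint union of disks $U$ whose doubles $2U$ miss $S_{k_0}$. For one of them the event $Y\cap\{z_0\in U\}$ has probability greater than $m(U)/2$.

If a branch $\phi$ of $f^{-k}$ on $2U$ takes a value $s\in S$, it takes it at $f^k(s)$, and this determines $\phi$. So there are at most $\#S$ such branches, and none if $k<k_0$. Given $z_0$, the probability that $Y$ holds and $z_{-k}=\phi(z_0)$ is at most $e^{-ck}$. Any other branch can be pulled back one more step. Hence, with probability at least $m(U)/4$, the event $Y$ holds, $z_0\in U$, and for every $k$ some branch of $f^{-k}$ on $2U$ sends $z_0$ to $z_{-k}$.

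Take a regular set $G$ with $m(G)>1-m(U)/16$. For given $k\ge k_0$, consider the branches $\phi$ that occur in this way with $z_0,z_{-k}\in G$. The sets $\phi(U)$ are disjoint and have total measure at least $m(U)/8$. Each meets $G$, and
$$|\phi'(z_0)|^2=\beta(z_{-1})\cdots\beta(z_{-k})\,h(z_0)/h(z_{-k})\le Ce^{-ck}.$$
By Koebe's theorem and regularity, every Borel set $X\subset U$ satisfies
$$m(\phi(X))\ge\big(c_1|X|/|U|-o(1)\big)\,m(\phi(U))\qquad(k\to\infty),$$
uniformly in $\phi$, with $c_1>0$ absolute. Summing over $\phi$ and using invariance gives $m(X)\ge c_1m(U)|X|/(8|U|)$.
\end{proof}

\section{The Julia set: invertible densities}

\begin{prop}\label{invertible}
No invertible invariant density vanishes off $J$.
\end{prop}

Suppose $h$ is such a density. We shall find iterates close to the identity at all small scales, and show that they rotate round disks that fill almost all of the area. Lemma~\ref{tame} allows too few centers for such a packing.

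After discarding null sets, $K=\{h>0\}$ is a subset of $J$ without periodic points, $f$ maps $K$ injectively into itself, and
\begin{equation}\label{jac}
h(f^n(z))\,|(f^n)'(z)|^2=h(z)\qquad(z\in K,\ n\ge0).
\end{equation}
Fix a regular set $G\subset K$ of positive measure. By the ergodic theorem and Egorov's theorem there are $\theta>0$ and a compact set $G'\subset G$ of positive area such that, for all $y\in G'$ and all large $N$,
\begin{equation}\label{freq}
\#\{j:N<j\le2N,\ f^j(y)\in G\}\ge\theta N .
\end{equation}

\noindent{\bf Notation:} In this section points, scales and numbers of iterates depend on an index that tends to infinity. We suppress the index and pass to subsequences freely. We write $a\ll b$ if $a/b\to0$. Convergence {\em at scale $t$ around $x$} means locally uniform convergence in the coordinate $(z-x)/t$. By Koebe's theorem, maps that are univalent on $D(x,\Lambda t)$ with $\Lambda\to\infty$ are asymptotically affine at scale $t$.

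\subsection{Returns close to the identity}

We begin by rescaling at density points, as is done for line fields \cite{Mc}. A {\em Killing field} is a function $i\alpha\zeta+\alpha'$ with $\alpha$ real and $\alpha'\in\CC$.

\begin{lemma}\label{flat}
Let $x,x'\in G$ and $t\to0$.
\begin{enumerate}
\item If $(f^n(x+t\zeta)-x')/t$ converges on a domain to a non-constant map $F$, then $F$ is affine. If $x=x'$, it is an isometry.
\item If $\kappa\to0^+$ and $(f^n-\id)(x+t\zeta)/(\kappa t)$ converges on a domain to $V$, then $V$ is a Killing field.
\end{enumerate}
\end{lemma}

\begin{proof}
After rescaling, $h$ tends in measure to a positive constant at each end. So (\ref{jac}) gives $|F'|^2=\lim h(x)/h(x')$, which proves 1. In 2, for small $\tau>0$, the $\lfloor\tau/\kappa\rfloor$-th iterate of $f^n$ converges locally to the time $\tau$ map of $V$. This map is an isometry by 1, so ${\rm Re}\,V'=0$.
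\end{proof}

\begin{lemma}\label{return}
If $y\in G'$ and $t\to0$, there is $n\ge1$ such that $f^n\to\id$ on $\CC$ at scale $t$ around $y$.
\end{lemma}

\begin{proof}
It suffices to obtain convergence on the unit disk, along a subsequence, for arbitrary sequences $y$ and $t$. That gives $\inf_{n\ge1}\sup_{D(y,t/2)}|f^n-\id|=o(t)$ uniformly on $G'$, and we may then replace $t$ by $\Lambda t$, with $\Lambda\to\infty$ slowly.

Let $N$ be the last time at which $f^N$ is injective on $D(y,t)$. It is finite by (J2). It tends to infinity because no iterate has a critical point on the compact set $G'$.

For each $j$ counted in (\ref{freq}), put $y_j=f^j(y)$. Let $\phi_j$ be the branch of $f^{-j}$ with $\phi_j(y_j)=y$, on its maximal disk $D(y_j,\sigma_j)$. By (\ref{jac}), $|\phi_j'(y_j)|$ is bounded above and below. Since $j>N$, the one-quarter theorem gives $\sigma_j\le Ct$. By lemma~\ref{flat}, $\phi_j$ is asymptotically affine at scale $\sigma_j$, uniformly in $j$.

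Fix $M$ and apply lemma~\ref{obst} with $Z=S_{2N}$. Eventually each $j$ is assigned at least $M$ points of $Z$. As $\#Z\le2N\#S$, some point $a$ is assigned to at least $\theta M/(2\#S)$ indices. Their radii $\sigma_j$ lie in $[\gamma(a),C_0M\gamma(a)]$, so at least $cM/\log(C_0M)$ of them lie in one interval $[\sigma,2\sigma]$. For these indices $|y_j-a|\le8\sigma$. Letting $M\to\infty$ slowly, we find two of them, $j<k$, with
$$|y_j-y_k|\ll\sigma,\qquad \phi_j'(y_j)-\phi_k'(y_k)\to0 .$$

Then $\psi=\phi_j\circ f^k$ tends to the identity on a small disk at scale $\sigma$ around $y$. Put $n=k-j<N$, so that $f^j\circ\psi=f^j\circ f^n$. For a set of points $z$ of positive area, both $z$ and $\psi(z)$ lie in $K$. There $\psi(z)=f^n(z)$, because $f$ is injective on $K$. Hence $\psi=f^n$, so $|f^n(y)-y|\ll t$ and $(f^n)'(y)\to1$. Finally, $f^n$ is injective on $D(y,t)$, and its limit there at scale $t$ is affine by lemma~\ref{flat}. So the limit is the identity.
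\end{proof}

From now on $y\in G'$ is a fixed density point of $G'$.

\Definition The {\em first return at scale $t$} is $R=f^q$, where $q\ge1$ is least such that $|f^q-\id|\le t/100$ on $D(y,t)$. We write $v=R-\id$.
\smallbreak

Let $t\to0$. Then $q\to\infty$, since $y$ is not periodic. Also $q$ is at most the integer $n$ of lemma~\ref{return}. Hence, for some $\Lambda\to\infty$,
\begin{equation}\label{univ}
f^k\text{ is injective on }D(y,\Lambda t)\text{ for all }k\le q .
\end{equation}
By lemma~\ref{flat}, $R$ converges at scale $t$ to an isometry of the plane. By minimality, no sequence $f^k$ with $1\le k<q$ converges to the identity at this scale.

\subsection{Fixed points of the first return}

\begin{lemma}\label{few}
Suppose $R\to\id$ at scale $t$. For each fixed $L$, the number of fixed points of $R$ in $D(y,Lt)$ is bounded.
\end{lemma}

\begin{proof}
Let $X$ be this set of fixed points, and suppose $\#X\to\infty$. For $j<q$ put $t_j=t|(f^j)'(y)|$. Since $R$ commutes with $f^j$, (\ref{univ}) shows that $R\to\id$ at scale $t_j$ around $f^j(y)$, uniformly in $j$.

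At each $w\in f^j(X)$, the branch $\phi$ of $R^{-1}$ that fixes $w$ therefore has $\phi'(w)\to1$ and a maximal radius $\sigma\gg t_j$. It has at least $\#X$ fixed points in $D(w,\sigma/10)$. By Koebe's theorem it tends to the identity at scale $\sigma$, so $w$ is tame. Lemma~\ref{tame}, with $Z=S_q$, gives
\begin{equation}\label{total}
\#\bigcup_{j<q}f^j(X)\le Cq .
\end{equation}

Each $f^j$ is injective on $X$. If $f^j(X)$ meets $f^{j+k}(X)$, with $0\le j<j+k<q$, then applying $f^{q-j}$ shows that $f^k(X)$ meets $X$. We claim that this happens for boundedly many $k\in[1,q)$. The union in (\ref{total}) then has at least $cq\#X$ points, which is a contradiction.

Suppose $f^k(w_1)=w_2$ with $w_1,w_2\in X$. If $(f^k)'(w_1)\to0$, then by (\ref{univ}) the image of $D(y,t)$ lies in a disk of radius $o(t)$ about $w_2$. By regularity this disk has measure $o(t^2)$, whereas invariance gives it measure at least $m(D(y,t))\ge ct^2$. So $|(f^k)'(w_1)|$ is bounded below. The same applies to $f^{q-k}$, which maps $w_2$ to $w_1$. The product of the two derivatives tends to $1$, so both are also bounded above.

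These maps $f^k$ thus form a precompact family at scale $t$, with invertible affine limits. If their number were unbounded, two of them, $f^k$ and $f^{k'}$ with $k<k'$, would have the same limit. Then $f^{k'-k}\to\id$, contrary to minimality.
\end{proof}

\subsection{Rotating disks}

The polygons in the next proof play the role of P\'erez-Marco's quasi-invariant curves \cite{PM}.

\begin{lemma}\label{disk}
Suppose $R$ converges at scale $t$ to a translation, possibly the identity. Let $x\in G'$ with $|x-y|=O(t)$, and put $s=|v(x)|$. Then $R$ has a fixed point $p$ such that $d=|p-x|$ satisfies $s\ll d\to0$, and the following holds whenever $s\ll\sigma=O(d)$.

At scale $\sigma$ around $x$ there is a disk or half plane $B$, with $0\in\partial B$, on which $v/\sigma\to0$ and positive multiples of $v$ converge to a non-zero Killing field tangent to $\partial B$. If $\sigma\ll d$, then $B$ is a half plane. Otherwise it is a disk centered at the limit of $p$.
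\end{lemma}

\begin{proof}
{\em Step 1: a closed polygon.} We have $0<s=O(t)$, and $v/v(x)\to1$ at scale $s$ around $x$. By lemma~\ref{return}, some $f^l$ tends to the identity at scale $s$ around $x$. Clearly $l\ne q$. If $l<q$, then $f^l\to\id$ at scale $t$ by (\ref{univ}), contrary to minimality. So $l>q$.

The maps $f^j$, $0\le j<l$, are injective wherever $f^l$ is, so they are asymptotically affine at scale $s$, uniformly in $j$. Put $x_j=f^j(x)$ and $\lambda_j=(f^j)'(x)v(x)$. From $v\circ f^j=f^j\circ R-f^j$ we obtain
$$v=(1+o(1))\lambda_j\quad\text{on }D(x_j,2|\lambda_j|).$$

For $q\le k<l+q$, let $j$ be the remainder of $k$ modulo $l$, and draw the directed segment from $x_k$ to $x_{j+q}$. It starts at $f^j(x)$ or $f^j(f^l(x))$ and ends at $f^j(R(x))$. So it lies in the disk above, and its vector is $(1+o(1))\lambda_j$. The map $k\mapsto j+q$ is a permutation, so these segments form closed polygons.

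Subdivide the segments at their intersections and erase loops. This gives a simple closed polygon $\Gamma$ that contains part of the segment from $f^l(x)$ to $R(x)$. On $\Gamma$ the function $v$ does not vanish and makes an angle $o(1)$ with the direction of travel. Let $\Delta$ be the interior of $\Gamma$.

At scale $s$ around $x$, all sides of $\Gamma$ have asymptotically the same direction. Consecutive crossings of a Jordan curve with a transversal segment have opposite signs, so only one arc of $\Gamma$ is visible at this scale. Thus $\Delta$ converges to a half plane with $0$ on its boundary. The winding number of $v$ along the positively oriented $\Gamma$ is $1$. Hence $v$ has exactly one zero $p$ in $\Delta$, it is simple, and $d\gg s$.

\smallskip
{\em Step 2: the Riemann map.} Let $\Lambda\to\infty$ so slowly that $\Lambda s\ll\min(d,\sigma)$, that $\Lambda s\to0$, and that there is $z_*\in\Delta$ with
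$$|z_*-x|=\Lambda s,\qquad\dist(z_*,\Gamma)=(1+o(1))\Lambda s,\qquad|v(z_*)|=(1+o(1))s .$$
Let $\phi:\DD\to\Delta$ be conformal, with $\phi(0)=p$ and $\phi^{-1}(z_*)=\tanh(\tau_*/2)>0$. By Koebe's theorem $\tau_*\to\infty$. The function
$$W(w)=\pm\frac{v(\phi(w))}{iw\phi'(w)}$$
is holomorphic and has no zeros. Choose the sign according to the orientation of $\Gamma$. By the Schwarz--Christoffel formula, a branch of $\arg W$ is then a bounded harmonic function with boundary values $o(1)$. Therefore $\arg W\to0$ and $(1-|w|^2)W'/W\to0$, uniformly on $\DD$.

For $0\le\tau\le\tau_*$ and $r=\tanh(\tau/2)$, put
$$z(\tau)=\phi(r),\qquad\ell(\tau)=(1-r^2)|\phi'(r)|,\qquad\kappa(\tau)=|W(r)|/(1-r^2).$$
Then $|z'|=\ell/2$, $|v(z)|=r\kappa\ell$, and $\ell/4\le\dist(z,\Gamma)\le\ell$. We have $\kappa(\tau_*)=O(1/\Lambda)$ and $(\log\kappa)'=r+o(1)$, so $\kappa\to0$ uniformly.

Consider any sequence $\tau$ with $|z(\tau)-x|\le3\ell(\tau)$ and $\ell(\tau)\to0$. The maps
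$$u\mapsto\frac1\ell\left(\phi\Big(\frac{u+r}{1+ru}\Big)-x\right)$$
converge to a univalent map $\Phi$ on $\DD$. Write $r\in[0,1]$ also for the limit of $r$. At scale $\ell$ around $x$, the function $v/(\kappa\ell)$ converges on $\Phi(\DD)$ to the function $V$ given by
$$V(\Phi(u))=\pm i(u+r)(1+ru)\Phi'(u).$$
By lemma~\ref{flat}, $V$ is a Killing field.

The field $i(u+r)(1+ru)$ generates a group of automorphisms of $\DD$, elliptic if $r<1$ and parabolic if $r=1$. In the first case $V$ generates rotations about $\Phi(-r)$, so $\Phi(\DD)$ is a round disk with that center. In the second case $V$ has no periodic orbits, so it is constant and $\Phi'(u)$ is a multiple of $(1+u)^{-2}$; the image is a half plane. In both cases $\Phi$ is M\"obius, $V$ is tangent to $\partial\Phi(\DD)$, and $\Phi''(0)=-2r\Phi'(0)$. The last equality gives
\begin{equation}\label{ell}
(\log\ell)'(\tau)=-\tanh(\tau/2)+o(1).
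\end{equation}

\smallskip
{\em Step 3: moving to the center.} Fix a small $\delta>0$. Eventually there is no disk $D(z,\delta/8)$ with $\dist(z,G)\le3\delta$ on which $|v|\le\delta$. Otherwise, as $q\to\infty$, (J1) would give a disk of radius $\delta/10$ near $G$ that misses $J$. On it $h=0$, contrary to regularity. We may therefore let $\delta\to0$ so slowly that this property persists and $\delta\gg\Lambda s$.

Let $[\tau_1,\tau_*]\subset[0,\tau_*]$ be the largest interval on which $|z-x|\le3\ell$ and $\ell\le\delta$. Both inequalities are strict at $\tau_*$. Step 2 applies to every sequence in this interval, so (\ref{ell}) holds there uniformly. Also $\ell(\tau_1)<\delta$, because $v=o(\ell)$ on $D(z,\ell/8)$. For $\tau_1\le\tau\le\tau'\le\tau_*$, integrating (\ref{ell}) gives
$$\ell(\tau')\le\ell(\tau)\,\frac{\cosh^2(\tau/2)}{\cosh^2(\tau'/2)}\,e^{o(1)(\tau'-\tau)} .$$
In particular $\ell(\tau_*)\le(1+o(1))\ell(\tau)$. Integrating $|z'|=\ell/2$ now gives
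\begin{equation}\label{near}
|z(\tau)-x|\le(1+o(1))\Big(\ell(\tau_*)+\frac{\ell(\tau)}{1+r}\Big)\le(2+o(1))\,\ell(\tau).
\end{equation}
So both inequalities are strict at $\tau_1$ as well, and $\tau_1=0$.

Take $\tau=0$. Since $\ell(\tau_*)\ll\ell(0)$, (\ref{near}) puts the limit of $x$ in the closure of the limit disk, which has center $p$ and radius $\ell(0)$. It is not in the open disk, because $x$ is within $O(s)$ of $\Gamma$. Hence $d=(1+o(1))\ell(0)\to0$, and the lemma holds when $\sigma$ is comparable to $d$.

If $\sigma\ll d$, choose $\tau$ with $\ell(\tau)=\sigma$. Then $\tau\to\infty$ by (\ref{ell}). The limit is a half plane whose boundary is at distance $\sigma/2$ from $z(\tau)$, and (\ref{near}) gives $|z(\tau)-x|\le(1/2+o(1))\sigma$. As before, the limit of $x$ lies on the boundary.
\end{proof}

\subsection{The packing argument}

\Definition A disk $D(p,\rho)$ is a {\em vortex} if, for some $n\ge1$ and some complex $\mu$ with $0<|\mu|\le1/10$, we have $(f^n)'(p)=1+\mu$ and
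$$|f^n(z)-z-\mu(z-p)|\le|\mu||z-p|/10\qquad(z\in D(p,\rho)).$$
Then $p$ is the only fixed point of $f^n$ in the disk.
\medskip

\noindent{\sc Proof of proposition~\ref{invertible}.}
There are vortices $D(p,\rho)$ with $p\to y$ and $|p-y|\le2\rho$. To see this, take first returns at any scales $t\to0$. If they converge to a non-trivial rotation, use the fixed point near its center. If they converge to a translation, apply lemma~\ref{disk} with $x=y$ and $\sigma=d$, and take $\rho=3d/4$.

The supremum of the radii of the vortices centered at $p$ tends to $0$. Otherwise we could choose them of a fixed radius. Their periods $n$ would tend to infinity, since $y$ is not periodic, and (J1) would contradict $y\in J$. So, enlarging $\rho$, we may assume that $\rho\to0$ and
\begin{equation}\label{max}
D(p,\rho)\text{ is a vortex and }D(p,2\rho)\text{ is not.}
\end{equation}
Let $n$ and $\mu$ belong to this vortex, and let $R$ be the first return at scale $t=3\rho$. The point $R(p)$ lies in the vortex and is fixed by $f^n$, so $R(p)=p$. If $R$ converged to a non-trivial rotation, $D(p,2\rho)$ would be a vortex. Hence $R\to\id$.

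We now work at scale $\rho$ around $p$. By lemma~\ref{few}, the fixed points of $R$ converge to a locally finite set $X$ that contains $0$. Let $\zeta$ range over a countable dense subset of $\CC\setminus X$. As $y$ is a density point of $G'$, there are points $x\in G'$ converging to $\zeta$. For them $s\ll\rho=O(d)$, so lemma~\ref{disk} applies with $\sigma=\rho$.

Along a diagonal subsequence we obtain sets $B_\zeta$ with $\zeta\in\partial B_\zeta$, each a half plane or a disk centered at a point of $X$. Each carries a Killing field tangent to its boundary. If two of the sets overlap, their fields are proportional, since both are limits of multiples of $v$. They are then concentric disks, or half planes with parallel boundaries.

For $a\in X$ let $B(a)$ be the union of the disks centered at $a$. Let $H$ be the union of the half planes. These all have parallel boundaries, since any two that do not would overlap. The sets $B(a)$ and $H$ are pairwise disjoint. They form a locally finite family, because $X$ is locally finite and only finitely many disjoint large disks can meet a bounded set. Their closures therefore cover the plane.

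No $B(a)$ is a non-empty bounded disk. For its boundary circle would be covered by the closures of finitely many of the other sets, each of which meets that circle in at most two points. So either $B(a)=\CC$ for some $a$, or every $B_\zeta$ is a half plane.

In the first case, multiples of $v$ converge on the whole plane to a Killing field that vanishes only at $a$. Since $v(p)=0$, we have $a=0$. Then $D(p,2\rho)$ is a vortex, contrary to (\ref{max}).

In the second case, choose $|\zeta|<1/10$. The field on $B_\zeta$ is a non-zero constant $V$. Put $k=\lfloor1/(10|\mu|)\rfloor$ and $g=f^{nk}$. Each application of $f^n$ in the vortex multiplies $|z-p|$ by at most $1+1.1|\mu|$, so $g$ maps $D(p,\rho/2)$ into $D(p,\rho)$. Since $1/20\le k|\mu|\le1/10$, we have $1/25\le|g'(p)-1|\le1/9$. By lemma~\ref{flat}, $g$ converges on $D(0,1/2)$ to a rotation $\xi\mapsto\omega\xi$ with $0<|\omega-1|\le1/9$.

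The half plane $B_\zeta$ contains a disk $D(\xi,1/10)$ with $|\xi|\le1/5$, so it contains both $\xi$ and $\omega\xi$. The identity $v\circ g=g\circ R-g$ at $\xi$ gives $V=\omega V$ in the limit. This is a contradiction.
$\;\square$\medskip

Theorem~\ref{main} now follows. By proposition~\ref{invertible}, $h$ has no invertible part, so $\chi>0$ almost everywhere. Proposition~\ref{noninv} gives a disk $U$ on which $h$ is bounded below, and necessarily $U\subset J$. A compact set that avoids the exceptional point lies in some $f^n(U)$, and (\ref{inv}) bounds $h$ below on it. Hence $J=\CC$ and $m$ is equivalent to area. The same applies to the normalized restriction of $m$ to any invariant set of positive measure, so $m$ is ergodic. It is therefore the only absolutely continuous invariant probability.

\section{The family $\FFF$}

\begin{thm}\label{family}
Let $f$ be a non-affine entire function with $f'=Pe^Q$, where $P$ and $Q$ are polynomials. Then every invariant probability measure on $J$ is singular with respect to area.
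\end{thm}

By corollary~\ref{poly} we may assume that $d=\deg Q\ge1$. As in that corollary, it is enough to exclude an invariant density $h$ that vanishes off $J$. As in \cite{DS}, we shall bound $h$ below and then show that return times are too long. Our use of squares that spread out near infinity goes back to \cite{Ly2,Re}.

\subsection{Asymptotic tracts}

Let $\theta_1,\dots,\theta_d$ be the directions in which the leading term of $Q$ is negative, and let $b_k$ be the limit of $f$ in the direction $\theta_k$. Integration by parts gives the standard expansion (see \cite{He})
$$f(z)-b_k=\frac{P(z)}{Q'(z)}e^{Q(z)}(1+o(1)),\qquad z\to\infty,\quad|\arg z-\theta_k|\le\frac{5\pi}{4d}.$$
The singular values of $f$ are the $b_k$ and finitely many critical values, so theorem~\ref{main} applies. For every large $z$ there is an asymptotic value $b$ such that, on $D(z,c|z|)$, a branch
\begin{equation}\label{tract}
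L=\log(f-b)\quad\text{is defined and satisfies}\quad L'=(1+o(1))Q' .
\end{equation}

\begin{lemma}\label{tail}
For almost every large $z$ we have $h(z)\ge c|z|^{-3}$.
\end{lemma}

\begin{proof}
Apply (\ref{tract}) along a ray on which the leading term of $Q$ is positive. Every large $z$ has a preimage $z'$ with $|z'|$ comparable to $(\log|z|)^{1/d}$ and $|f'(z')|\le C|z||z'|^{d-1}$. By (\ref{inv}), $|z|^3h(z)\ge|z'|^3h(z')$ for almost every large $z$. Repeating this, we reach a fixed compact annulus that avoids the exceptional point. There $h$ is bounded below by theorem~\ref{main}.
\end{proof}

\subsection{Virtual cycles}

Let $T\to\infty$, and put $N=\lfloor e^{T/8d}\rfloor$ and $\Lambda=e^{T/2d}$. The {\em special radii} of a point $a$ are $\nu(a)=(1+|a|)^{1-d}$ and the non-zero distances from $a$ to the zeros of $P$.

Suppose $|u|<e^{-T}\nu(a)$, and $|u|$ is not within a factor $e^T$ of a special radius of $a$. Let $k-1$ be the number of zeros of $P$ in $D(a,|u|)$. For $|u'|\le|u|$ we have $Q(a+u')-Q(a)=O(e^{-T})$. Factoring $P$ gives
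$$f'(a+u')=A\big(u'^{\,k-1}+O(e^{-T}|u|^{k-1})\big)$$
for some $A\ne0$. Integrating, we obtain
\begin{equation}\label{mono}
\frac{uf'(a+u)}{f(a+u)-f(a)}=k\,(1+O(e^{-T})).
\end{equation}

For an asymptotic value $b$, set
$$a_j=f^j(b),\qquad g_j(w)=f^j(b+e^w)-a_j,\qquad M_j(x)=\max_{{\rm Re}\,w=x}|g_j(w)| .$$
The real number $x$ records the depth in the tract. By the maximum principle, $M_j(x)e^{-x}$ is non-decreasing.

\Definition The {\em exit time} of $x$ is the least $j$ with $M_j(x)>\nu(a_j)$, or $\infty$ if there is none. We call $x$ {\em admissible} if, for every $j\le N$ not exceeding the exit time, the interval $[M_j(x-2),M_j(x+2)]$ contains no number within a factor $e^T$ of a special radius of $a_j$. A {\em box} for $b$ is a unit square of the integer grid whose center has admissible real part.
\smallbreak

By monotonicity, the inadmissible values of $x$ are covered by $CN$ intervals of length $2T+4$. Every $x\ge T+C$ is admissible, with exit time $0$.

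The next lemma describes the approximate virtual cycles. A box follows the orbit of its asymptotic value. If it leaves that orbit by time $N$, almost all of it goes near infinity and returns to boxes.

\begin{lemma}\label{cycle}
Let $W$ be a box for $b$, with exit time $j$. If $i<j$ and $i\le N$, then $|g_i|<e^{-T}$ on $W$.

Suppose $j\le N$. Then, apart from a proportion $o(1/N)$, the box $W$ is covered by sets $\psi(W')$ with disjoint interiors. Here $W'$ is a box for an asymptotic value $b'$, the map $\psi:2W'\to W$ is univalent on the doubled square, and
$$|f^j(b+e^{\psi(w)})|\ge\Lambda,\qquad f^{j+1}(b+e^{\psi(w)})=b'+e^w .$$
\end{lemma}

\begin{proof}
Let $x$ be the real part of the center of $W$. For $i<j$ and $i\le N$, admissibility gives $M_i(x+2)<e^{-T}\nu(a_i)$, which proves the first statement.

Now let $j\le N$, and let $H_i$ be the strip $|{\rm Re}\,w-x|\le2-i/(N+1)$. We claim that for $i\le j$ there are integers $\kappa_i\ge1$ such that
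\begin{equation}\label{logder}
g_i'/g_i=\kappa_i(1+O(e^{-T}))^i\ \text{ on }H_i,\qquad|g_i|\ge M_i(x-2)\ \text{ on }H_{i+1}.
\end{equation}
The first assertion holds for $i=0$. Assume it for $i$. Given $w\in H_{i+1}$, integrate $g_i'/g_i$ to $w$ from a point on the left edge of $H_i$ where $|g_i|$ is largest. By periodicity we may choose that point within vertical distance $\pi$ of $w$. Then $\log|g_i|$ increases by at least $\kappa_i(1/(N+1)-CNe^{-T})>0$, which gives the second assertion. If $i<j$, admissibility now shows that (\ref{mono}) applies at $a_i$, with $u=g_i(w)$ and the same $k$ throughout $H_{i+1}$. The chain rule gives the first assertion for $i+1$.

In particular, $|g_j|\ge e^T\nu(a_j)$ on $W$. Divide $W$ into equal squares $V$ of side $1/\lceil\kappa_j\Lambda\rceil$. On each of them the map $z=a_j+g_j(w)$ has asymptotically constant derivative. Its image has size comparable to $\rho/\Lambda$, where $\rho$ is the value of $|g_j|$ at the center of $V$.

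Discard $V$ if its image meets $D(0,\rho\Lambda^{-1/2})$. On such a square $\arg g_j$ is within $C\Lambda^{-1/2}$ of $\arg(-a_j)$. By (\ref{logder}), $\arg g_j$ increases along vertical lines at rate $(1+o(1))\kappa_j$. So we discard a proportion $O(\Lambda^{-1/2})$ of $W$.

On the other squares $\rho\le\Lambda^{1/2}|z|$, and so $1+|a_j|\le C\Lambda^{1/2}\max(1,|z|)$. Combined with $\rho\ge e^T\nu(a_j)$, this gives
$$|z|\ge ce^{3T/4d}\ge\Lambda,\qquad(\rho/\Lambda)\,|z|^{d-1}\ge ce^T\Lambda^{-(d+1)/2}\ge ce^{T/2}.$$
The image of $V$ has diameter $o(|z|)$, so (\ref{tract}) applies on it for some $b'$. The map $w\mapsto L(a_j+g_j(w))$ has asymptotically constant derivative on $V$, and is therefore univalent. Its image has diameter $\ell\ge ce^{T/2}$, area comparable to $\ell^2$, and perimeter $O(\ell)$.

All but an area $O(NT\ell)$ of this image is covered by boxes whose doubles it contains. Take $\psi$ to be the inverse map on these doubles. The total proportion lost is $O(\Lambda^{-1/2}+NTe^{-T/2})=o(1/N)$.
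\end{proof}

\subsection{Return times}

\noindent{\sc Proof of theorem~\ref{family}.}
Let $E$ be the union of $\{|z|\ge\Lambda\}$ and the disks $D(f^i(b),e^{-T})$, where $b$ is an asymptotic value and $0\le i\le N$.

Start with a box $W$ for $b$ and apply lemma~\ref{cycle} repeatedly. Compositions of the maps $\psi$ are univalent on doubled squares, so their distortion on boxes is bounded by an absolute constant. Each round therefore loses a proportion $o(1/N)$, and takes at least one iterate. Hence, for all $w\in W$ outside a proportion $o(1)$,
\begin{equation}\label{stay}
f^i(b+e^w)\in E\qquad(0\le i<N).
\end{equation}

On a ray where the leading term of $Q$ is positive, choose $z_1$ with $\log|f(z_1)-b|=2T$, where $b$ is given by (\ref{tract}). Then $|z_1|$ is comparable to $T^{1/d}$. Let $W$ be a grid square that contains $L(z_1)$; it is a box. The local inverse of $L$ maps $W$, with bounded distortion, onto a set of area at least $cT^{-2}$ near $z_1$. From this set remove the points whose image in $W$ fails (\ref{stay}), and remove the disks of $E$, which have total area $O(Ne^{-2T})$. Call the remainder $A$. By lemma~\ref{tail}, $m(A)\ge cT^{-5}$.

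The set $A$ misses $E$, while $f^k(A)\subset E$ for $1\le k\le N$. So the sets $f^{-k}(A)$, $0\le k\le N$, are pairwise disjoint, and invariance gives
$$1\ge(N+1)\,m(A)\ge c\,e^{T/8d}\,T^{-5}.$$
This is false for large $T$.
$\;\square$

\begin{remark}\rm
We used the absence of poles in lemma~\ref{obst}, in counting the zeros inside $\Gamma$, and in section 6. We make no claim for rational or other meromorphic maps. Indeed, some Misiurewicz meromorphic maps do have invariant densities \cite{KS2}. Nor do our results exclude infinite absolutely continuous invariant measures, which exist for Misiurewicz exponential maps \cite{DS}.
\end{remark}

\end{document}
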